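# Uniform spectral convergence and exact prescription of small eigenvalues of hyperbolic surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We make the spectral convergence theorem of Fissmer and Hamenstädt uniform and quantitative, and use it to solve two inverse problems. Every finite list in (0,1/4), with arbitrary multiplicities, is exactly the beginning of the positive spectrum of a closed hyperbolic surface of every large genus. For 0<ν<1/4, we determine all finite and infinite lists that occur as the spectrum below ν of a hyperbolic surface whose essential spectrum begins at ν.

## 1. Introduction

Manifolds are complete and Δ≥0. Hyperbolic surfaces are connected and orientable, with curvature −1. We use the following notation.

- $B(A,R)$ is the $R$-neighbourhood of $A$.
- $\mu_1(\Omega)$ is the bottom of the Dirichlet spectrum of Ω.
- $N_M(I)\in\mathbb N\cup\{\infty\}$ is the rank of the spectral projection $1_I(\Delta_M)$.
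- An *ε-embedding* (ε≤1) is a locally (1+ε)-bilipschitz homeomorphism between open sets.

### Previous results

Fissmer and Hamenstädt [FH, Theorem A], extending [CC], proved that Lipschitz convergence of manifold pairs implies Hausdorff convergence of the spectra below the bottom of the spectrum of the escaping sets. Their theorem gives no rate and needs a limit manifold.

Their application [FH, Theorem C], building on [BC, BCD], gives manifolds of curvature in [−1,0], hyperbolic in dimension two, with infinitely many eigenvalues below the essential spectrum. Finitely many of these have multiplicity at least a given number. The eigenvalues themselves are not prescribed.

Without curvature constraints, finite parts of the spectrum can be prescribed [CV]. In curvature −1, the best results I know are of two kinds.

- **Several eigenvalues near 0.** Pinching gives first eigenvalues of large multiplicity [BC, CCV]. Mukherjee [Mu] approximates any finite list after rescaling the curvature, which in curvature −1 approximates only ratios. Erchenko, Jakobson and Tsypin [EJT] ask which lists in [0,1/4] occur in a given genus, and treat the pinching limit in genus 3.
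- **One eigenvalue in the whole range.** Hide and Magee [HM] obtained $\lambda_1\to1/4$. Magee [Ma] and Hide–Petri [HP] showed that the values of $\lambda_1$ on arithmetic surfaces are dense in [0,1/4].

For regular graphs, the joint limit points of the top eigenvalues are known [AW, DM].

### New results

**Theorem 1.** Let $0\le\Lambda<\nu$ and $0<\kappa<\sqrt{\nu-\Lambda}$. There is a constant $C$, depending only on these numbers and the dimension, with the following property. Let $A\subset M$ be closed with $\mu_1(M\setminus A)\ge\nu$, and let $F:B(A,R)\to M'$ be an ε-embedding, with $R\ge3$. If $\eta:=C(\varepsilon+e^{-\kappa R})\le1$, then
$$N_M([a,b])\le N_{M'}([a-\eta,b+\eta])\qquad\text{for all }[a,b]\subset[0,\Lambda].$$

In the notation of [FH], apply this to $M_i$, the set $M_i\setminus\Omega_i$ and the map $F_i^{-1}$. It shows that the spectrum of $M_i$ in [0,Λ] lies within $O(\epsilon_i+e^{-\kappa r_i})$ of the limit spectrum, with multiplicities. The other assertions of their Theorem A follow from Lemma 2.1(b) below.

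The proof of Theorem 1 uses classical tools. Its uniformity lets us apply it to sequences with no limit, and this leads to our two main results.

**Theorem 2.** Let $0<\lambda_1\le\dots\le\lambda_N<\Lambda<1/4$. For every sufficiently large $g$ there is a closed hyperbolic surface of genus $g$ whose eigenvalues in [0,Λ], with multiplicity, are exactly $0,\lambda_1,\dots,\lambda_N$.

The bound 1/4 cannot be increased, because $\limsup\lambda_N\le1/4$ as $g\to\infty$ [Ch].

**Theorem 3.** Let 0<ν<1/4. Let $0<\lambda_0<\lambda_1\le\lambda_2\le\dots<\nu$ be a finite list, or an infinite list converging to ν. There is a hyperbolic surface $Y$ with $\min\sigma_{\rm ess}(Y)=\nu$ whose eigenvalues below ν, with multiplicity, are exactly this list. In every dimension at least 3, the same holds for a manifold with curvature in [−1,0].

The conditions on the list are necessary for hyperbolic surfaces. The lowest eigenvalue is simple, and eigenvalues below ν can accumulate only at ν. An eigenvalue 0 would force finite area, hence $\sigma_{\rm ess}\subset[1/4,\infty)$.

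Thus Theorem 3 replaces the finitely many lower bounds of [FH, Theorem C] by exact prescription of all eigenvalues below the essential spectrum and all their multiplicities. The endpoint 1/4 is not treated in Theorem 2 or Theorem 3.

### Method and quoted results

Each eigenvalue is carried by a *well*, a surface with a single low eigenvalue. Joining wells normally splits a repeated eigenvalue. We join each pair of wells with the same eigenvalue in two ways: directly, and through a *hub*. The two interactions have opposite signs and can be tuned to cancel.

Interaction matrices come from Helffer–Sjöstrand [HS], and stable multiplicities from Colin de Verdière [CV]. Filling wide cusps is modelled on Brooks [Br]. Planting localized eigenvectors in an expander has a precedent in [AW, DM].

Besides textbook material, we use four results.

**(Q1)** (Phillips–Sarnak [PS].) The bottom $\mu(w)$ of the spectrum of the Hecke group $\langle z\mapsto z+w,\ z\mapsto-1/z\rangle$ increases continuously and strictly from 0 to 1/4 as $w$ goes from 2 to ∞.

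**(Q2)** (Bordenave–Collins [BoC].) Let $\pi_n$ be a uniformly random homomorphism from a free group of rank two to $S_n$. For finitely many matrices $a_\gamma$, the norm of $\sum a_\gamma\otimes\pi_n(\gamma)|_{\mathbf 1^\perp}$ converges in probability to the corresponding norm in the regular representation. By approximation, the $a_\gamma$ may be compact operators.

**(Q3)** (Ahlfors–Yau Schwarz lemma [Y].) Let $g$ be a complete metric with $|K_g+1|\le\delta<1$ on an orientable surface of negative Euler characteristic. Then the conformal hyperbolic metric satisfies $(1-\delta)g\le\hat g\le(1+\delta)g$.

**(Q4)** (Poincaré–Miranda.) A continuous map from a $d$-dimensional box to $\mathbb R^d$ has a zero if, for each $j$, its $j$-th component has opposite signs on the two $j$-th faces.

## 2. Comparison of spectra

We compare resolvents through an identification operator, as in [Po]. Let $F$ be an ε-embedding of an open subset of $M$ into $M'$. Let $\vartheta:M\to[0,1]$ be 1-Lipschitz and supported in the domain of $F$. Put
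$$Ju=F_*(\vartheta u),\qquad J'v=\vartheta F^*v,\qquad S=(1+\Delta)^{-1},\qquad S'=(1+\Delta')^{-1}.$$
With $\tilde v=F^*v$, the product rule gives
$$\langle Ju,v\rangle_{H^1}-\langle u,J'v\rangle_{H^1}=\int\nabla\vartheta\cdot(u\nabla\tilde v-\tilde v\nabla u)+O(\varepsilon)\|u\|_{H^1}\|v\|_{H^1}.$$
For $u=Sa$ and $v=S'b$, the left side is $\langle(JS-S'J)a,b\rangle+O(\varepsilon)\|a\|\|b\|$. Hence
$$\|(JS-S'J)a\|\le C\big(\varepsilon\|a\|+\||\nabla\vartheta|\,Sa\|+\||\nabla\vartheta|\,\nabla Sa\|\big).\tag{2.1}$$

**Lemma 2.1.** Let $f\in C_0[0,\infty)$ and $\|u\|,\|v\|\le1$. The following hold uniformly over all manifolds of a given dimension.

(a) If $f$ is smooth and compactly supported, a (1+ε)-bilipschitz change of metric changes $\langle f(\Delta)u,v\rangle$ by $O_f(\varepsilon)$.

(b) If $u,v$ are supported in $K$ and $F:B(K,R)\to M'$ is an ε-embedding, then $\langle f(\Delta')F_*u,F_*v\rangle-\langle f(\Delta)u,v\rangle\to0$ as ε→0 and $R\to\infty$.

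(c) $\langle f(\Delta)u,v\rangle\to0$ as the distance between the supports of $u$ and $v$ tends to infinity.

*Proof.* Write $f(\Delta)=\tilde f(S)$.

For (a), take ϑ=1. By (2.1) and Duhamel's formula, $\|Je^{itS}-e^{itS'}J\|\le C|t|\varepsilon$. Now apply Fourier inversion to a smooth compactly supported extension of $\tilde f$.

For (b), take ϑ=1 on $K$ with $|\nabla\vartheta|\le2/R$. Then $\|JS-S'J\|\le C(\varepsilon+1/R)$. Approximating $\tilde f$ by polynomials gives $\|Jf(\Delta)-f(\Delta')J\|\to0$, which implies (b).

The same argument with $F=\mathrm{id}$ and $K=\operatorname{supp}u$ gives (c). ∎

The next lemma is an Agmon-type estimate, proved with Davies' exponential weights.

**Lemma 2.2.** Under the hypotheses of Theorem 1 on $M$ and $A$, put $E=1_{[0,\Lambda]}(\Delta)$ and $d=\operatorname{dist}(A,\cdot)$. Then $\|e^{\kappa d}E\|\le C(\Lambda,\nu,\kappa)$.

*Proof.* Choose ρ with $\nu':=\nu-(\pi/2\rho)^2>\Lambda+\kappa^2$. Put $\omega=\frac\pi2\min(1,(d-1)_+/\rho)$ and $V=\nu\cos^2\omega$. The identity
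$$\|\nabla u\|^2=\|\nabla(u\cos\omega)\|^2+\|\nabla(u\sin\omega)\|^2-\|u\nabla\omega\|^2$$
shows that $\mathcal H=\Delta+V\ge\nu'$. Differentiating $e^{-t\mathcal H}e^{t\Delta}E$ in $t$ and integrating gives
$$E=\int_0^\infty e^{-t\mathcal H}Ve^{t\Delta}E\,dt.$$
For $\varphi=\kappa\min(d,j)$, differentiating $\|e^\varphi e^{-t\mathcal H}u\|^2$ gives $\|e^\varphi e^{-t\mathcal H}e^{-\varphi}\|\le e^{-(\nu'-\kappa^2)t}$. Therefore
$$\|e^\varphi E\|\le\frac{\nu e^{\kappa(\rho+1)}}{\nu'-\kappa^2-\Lambda}.$$
Let $j\to\infty$. ∎

*Proof of Theorem 1.* Take ϑ=1 on $\{d\le R-2\}$ and ϑ=0 on $\{d\ge R-1\}$. For $u\in\operatorname{ran}E$, Lemma 2.2 applies to both $u$ and Δu. Caccioppoli's inequality then gives $\|u\|_{H^1(d\ge R-2)}\le Ce^{-\kappa R}\|u\|$. So, with $\eta_0=C_0(\varepsilon+e^{-\kappa R})$,
$$\|(JS-S'J)E\|\le\eta_0,\qquad\|Ju\|\ge(1-\eta_0)\|u\|\quad(u\in\operatorname{ran}E).$$
By enlarging $C$ in the theorem, we may assume that $\eta_0$ is small.

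We finish with the Davis–Kahan argument. Let $[c-h,c+h]$ be the image of $[a,b]$ under $x\mapsto1/(1+x)$. Let $P=1_{[a,b]}(\Delta)$, and let $P'$ be the spectral projection of $S'$ onto $\{|x-c|>h+4\eta_0\}$. The operator $Z=P'JP$ satisfies
$$\|(S'-c)Z-Z(S-c)\|\le\eta_0.$$
Thus $(h+4\eta_0)\|Z\|\le h\|Z\|+\eta_0$, that is, $\|Z\|\le1/4$. So $(1-P')J$ is injective on $\operatorname{ran}P$, which proves the theorem. ∎

## 3. Wells and hubs

Quotients of $\mathbb H^2$ by cyclic groups have spectrum $[1/4,\infty)$. Lifting to such a quotient gives the following fact.

**(H)** If Ω is a connected open subset of a hyperbolic surface and the image of $\pi_1(\Omega)$ is cyclic or trivial, then $\mu_1(\Omega)\ge1/4$.

In particular, a surface of finite type has discrete spectrum below 1/4.

Write a cusp as $\{y\ge1\}/(x\sim x+L)$, with angle $\theta=x/L\in\mathbb R/\mathbb Z$. The *standard* cusps, those with $L=1$, are embedded and disjoint. Fix a smooth $\chi:\mathbb R\to[0,1]$ with $\chi(y)=0$ for $y\le e$ and $\chi(y)=1$ for $y\ge e^2$. For $\lambda=s(1-s)$ with $1/2<s<1$, put
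$$\psi=(\Delta-\lambda)(\chi y^s).$$
This function is supported in $e\le y\le e^2$. We write $\psi_c$ for ψ placed in the cusp $c$, and $(a\psi)_c$ for $a(\theta)\psi(y)$.

Two distinct cusps *repel at* $\lambda\notin\sigma(\Delta)$ if
$$\langle(\Delta-\lambda)^{-1}\psi_c,\psi_{c'}\rangle<0.$$
This does not depend on the choice of disjoint cusp neighbourhoods. Indeed, changing $L$ multiplies $\psi_c$ by a positive number and adds $(\Delta-\lambda)v$, with $v$ compactly supported in $c$.

### 3.1 A negative scattering coefficient

For $w\ge2$, let $\Gamma_w$ be the free group generated by $T:z\mapsto z+w$ and $U:z\mapsto z/(wz+1)$. The surface $P_w=\Gamma_w\backslash\mathbb H^2$ is a sphere with three ends. Two are cusps. The third is a cusp if $w=2$ and a funnel if $w>2$. Since $\Gamma_w$ has index two in the Hecke group, $\min\sigma(P_w)=\mu(w)$.

Let $\mathcal C=\langle T\rangle\backslash\mathbb H^2$. The cusp $\{y\ge1\}/(x\sim x+w)$ embeds in both $P_w$ and $\mathcal C$.

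**Lemma 3.1.** The spectrum of $P_w$ below 1/4 is the simple eigenvalue $\mu(w)$. For $\mu(w)<\lambda<1/4$,
$$\beta(\lambda):=\langle(\Delta_{P_w}-\lambda)^{-1}\psi,\psi\rangle-\langle(\Delta_{\mathcal C}-\lambda)^{-1}\psi,\psi\rangle<0.$$

*Proof.* We use Otal's nodal domain argument [O]. Call a connected set *large* if its fundamental group has noncyclic image in $\Gamma_w$. By (H), if a continuous $0\ne v\in H^1(P_w)$ has Rayleigh quotient below 1/4, then $\{v\ne0\}$ has a large component.

View $P_w$ as a sphere with three punctures. A large open set contains a large compact subsurface, whose complementary components in the sphere are discs. None of these discs contains two punctures, since the subsurface would then lie in a disc with at most one. So every connected set disjoint from a large open set lies in a disc with at most one puncture.

It follows that no $L^2$ eigenfunction with eigenvalue below 1/4 changes sign. This proves the first assertion.

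Now put $\mathcal E=\chi y^s-(\Delta_{P_w}-\lambda)^{-1}\psi$. Then $\Delta\mathcal E=\lambda\mathcal E$, and $\mathcal E$ is in $H^1$ away from the cusp. In the cusp its zero Fourier mode is $y^s+\Phi y^{1-s}$ for some Φ, and the other modes decay exponentially in $y$.

On $\mathcal C$ we have $(\Delta_{\mathcal C}-\lambda)^{-1}\psi=(\chi-1)y^s$. Integration by parts gives $\int\psi\,y^{1-s}y^{-2}dy=-(2s-1)$. Hence
$$\beta(\lambda)=\langle y^s-\mathcal E,\psi\rangle=w(2s-1)\Phi.$$

It remains to show Φ<0. Positive solutions of $\Delta u=\lambda u$ exist only for $\lambda\le\mu(w)$, so $\mathcal E$ changes sign. Its negative part is in $H^1$ and has Rayleigh quotient λ. Therefore $\{\mathcal E<0\}$ has a large component.

Let Ω be the component of $\{\mathcal E>0\}$ containing the far part of the cusp. It lies in a once-punctured disc, so it lifts isometrically to $\mathcal C$. On this lift consider $v=(\mathcal E-y^s)_+$, extended by zero.

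The function $v$ vanishes near ∂Ω. It belongs to $H^1(\mathcal C)$: for large $y$ use the Fourier expansion, and on the rest of Ω both $\mathcal E$ and $y^s$ are in $H^1$. Integration by parts gives $\|\nabla v\|^2=\lambda\|v\|^2$, so $v=0$.

Thus $y^s-\mathcal E$ is a nonnegative solution on Ω which is positive near ∂Ω. By the strong maximum principle it is positive on Ω. Averaging over a high horocycle gives Φ<0. ∎

### 3.2 Covers with repelling cusps

Fix $\Lambda<\Lambda^+<1/4$.

**Lemma 3.2.** Let $\mu(w)<\Lambda$ and $q\ge1$. For all large $n$ there is a connected degree $n$ cover $H_n$ of $P_w$ with $q$ marked cusps above ∞, of widths $L_c\in[wn/2q,\,wn]$, such that:

(a) the spectrum of $H_n$ in $[0,\Lambda^+]$ is the simple eigenvalue $\mu(w)$;

(b) for each $\lambda\in(\mu(w),\Lambda)$, all fixed real $a,a'\in L^2(\mathbb R/\mathbb Z)$ and all marked cusps $c\ne c'$,
$$\langle(\Delta-\lambda)^{-1}(a\psi)_c,(a'\psi)_{c'}\rangle=\frac{L_cL_{c'}}{w^2n}\,\beta(\lambda)\int a\int a'+o(n).$$

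*Proof.* Take the cover defined by a uniformly random $\pi_n:\Gamma_w\to S_n$.

*Step 1: spectral gap.* This is a variant of [HM]. Call a function *new* if it sums to zero on every fibre. By (H) and Lemma 2.2, there is a compact $K\subset P_w$, independent of the cover, whose preimage $K_n$ carries at least half of the mass of every eigenfunction with eigenvalue at most $\Lambda^+$.

Choose $f\ge0$ in $C_c[0,1/4)$ with $f=1$ on $[0,\Lambda^+]$. A new unit eigenfunction $u$ with eigenvalue at most $\Lambda^+$ would satisfy
$$\langle f(\Delta)1_{K_n}u,1_{K_n}u\rangle\ge\langle1_{K_n}u,u\rangle^2\ge1/4.\tag{3.1}$$

The functions $x\mapsto h(\sqrt x)$, with $h$ even and $\hat h\in C_c^\infty$, are dense in $C_0[0,\infty)$. The corresponding operators have smooth kernels of finite propagation. Choose such a function $f_1$ with $\|f-f_1\|_\infty\le1/10$.

Unfolding to a fundamental domain writes $1_{K_n}f_1(\Delta)1_{K_n}$ as a finite sum $\sum a_\gamma\otimes\pi_n(\gamma)$, with fixed compact operators $a_\gamma$. In the regular representation this sum is a compression of $f_1(\Delta_{\mathbb H^2})$, so it has norm at most 1/10.

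By (Q2), with probability tending to one, $1_{K_n}f(\Delta)1_{K_n}$ has norm less than 1/4 on new functions. This excludes (3.1). Together with Lemma 3.1 it gives (a), and (a) implies connectedness.

*Step 2: cusps.* Cusps above ∞ correspond to cycles of $\pi_n(T)$, and the width is $w$ times the cycle length. Reveal the cycles successively. Each length is uniform between 1 and the number of remaining points. So with probability bounded below, the first $q$ cycles have lengths in $[n/2q,n/q]$. Mark them.

The expected number of points on cycles shorter than $\sqrt n$ is at most $\sqrt n$. We may therefore also require that there are at most $n^{3/4}$ such points. Condition on any $\pi_n(T)$ with these properties.

*Step 3: mixing.* Let $v,v'\in\mathbb C^n$ depend only on $\pi_n(T)$ and have entries bounded by 1. Write $\mathrm m(v)$ for the mean of the entries. We claim that for fixed $\gamma\notin\langle T\rangle$,
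$$n^{-1}\langle\pi_n(\gamma)v,v'\rangle-\mathrm m(v)\overline{\mathrm m(v')}\to0\quad\text{in probability.}\tag{3.2}$$

Follow the reduced word γ from two independent uniform points $x,x'$, revealing values of $\pi_n(U)^{\pm1}$ when needed. Each newly revealed value is uniform outside a set of bounded size. With probability $1-o(1)$, the starting points and the revealed values lie on $T$-cycles of length at least $\sqrt n$, and are pairwise more than $2|\gamma|$ $T$-steps apart.

Since γ is reduced, every $U^{\pm1}$-step then reveals a new value, and there is at least one such step. So $(x,\gamma x,x',\gamma x')$ is $o(1)$-close in total variation to four independent uniform points. Computing the mean and variance proves (3.2).

For a marked cycle $c$ and $j\in\mathbb Z$, let $v_{c,j}$ be supported on $c$, with value $e^{2\pi ijlw/L_c}$ at its $l$-th point. There are countably many choices of γ and of pairs of such vectors. By a diagonal argument we can choose $H_n$, for all large $n$, so that (a) holds and all the corresponding expressions (3.2) tend to zero.

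*Step 4: proof of (b).* We have $\|(a\psi)_c\|=O(\sqrt n\|a\|)$, and the resolvents are uniformly bounded. So it suffices to prove the sesquilinear form of (b) for $a=e^{2\pi ij\theta}$ and $a'=e^{2\pi ij'\theta}$. In this case $(a\psi)_c=\psi\otimes v_{c,j}+o(\sqrt n)$, and $\mathrm m(v_{c,j})=\delta_{j0}L_c/(wn)$ for large $n$.

Choose $G\in C_0[0,\infty)$ equal to $1/(x-\lambda)$ on $\{\mu(w)\}\cup[\Lambda^+,\infty)$. Let $G_1$ be a finite propagation approximation to $G$. Unfolding gives a finite sum
$$\langle G_1(\Delta)(\psi\otimes v),\psi\otimes v'\rangle=\sum_\gamma g_\gamma\langle\pi_n(\gamma)v,v'\rangle,$$
where the $g_\gamma$ do not depend on $n$ and
$$\sum_{\gamma\in\Gamma_w}g_\gamma=\langle G_1(\Delta_{P_w})\psi,\psi\rangle,\qquad\sum_{\gamma\in\langle T\rangle}g_\gamma=\langle G_1(\Delta_{\mathcal C})\psi,\psi\rangle.$$
Take $v=v_{c,j}$ and $v'=v_{c',j'}$. The terms with $\gamma\in\langle T\rangle$ vanish, because the cycles are distinct. The other terms are given by (3.2). Divide by $n$, let $n\to\infty$, and then let $G_1\to G$. ∎

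**Corollary 3.3 (wells).** Let $\xi\in(0,\Lambda)$ and $q\ge1$. For μ near ξ there are hyperbolic surfaces $W(\mu)$ of finite type, depending continuously on μ, whose spectrum in $[0,\Lambda^+]$ is the simple eigenvalue μ. They have at least one funnel and at least $q$ cusps. Given $\xi'\in(\xi,\Lambda)$, we can arrange that $q$ cusps repel pairwise at ξ′.

*Proof.* By (Q1), choose $w>2$ with $\mu(w)=\xi$. Fix one sufficiently large cover from Lemma 3.2, using $a=a'=1$ in (b). Now vary $w$ slightly, keeping the covering permutations. This is a small bilipschitz deformation, so the gap and the strict inequalities persist. By (Q1), μ can serve as the parameter. ∎

### 3.3 The ground state in the ends of a well

Let φ>0 be the unit ground state of $W(\mu)$, with $\mu=s(1-s)$. The following asymptotics are locally uniform in μ, with coefficients continuous in μ.

**Cusps.** In a standard cusp put $\rho=\log y$. Separation of variables gives
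$$\phi=b\,e^{(1-s)\rho}+\phi^\perp,\qquad b>0,\tag{3.3}$$
where $\phi^\perp$ and its derivatives decay faster than any exponential in ρ.

**Funnels.** In a funnel $dr^2+l^2\cosh^2r\,d\theta^2$, $r\ge0$, we have
$$e^{sr}\phi\to a(\theta),\qquad e^{sr}\partial_r\phi\to-s\,a(\theta),\qquad\int a>0.\tag{3.4}$$
The convergence is in $L^2(dr\,d\theta)$ on unit $r$-intervals tending to infinity.

To see this, let $v_j$ be the square-integrable solution of the $j$-th Fourier mode equation. It has no zeros, by (H), so we normalize $v_j(0)=1$. Then $e^{sr}v_j$ has a positive limit and $v_j'/v_j\to-s$. Testing the equations against $(v_j-v_0)_+$ and using (H) gives $v_j\le v_0$.

Dominated convergence in the Fourier series now proves the first limit. The second holds for each mode, and Caccioppoli's inequality controls the tail of the series. The zero mode of φ is positive, so $\int a>0$.

**Collars.** The operator $\mathcal L=-\partial_r^2-\tanh r\,\partial_r$ on $L^2(\mathbb R,\cosh r\,dr)$ is at least 1/4. So the solution of $\mathcal LQ=\mu Q$ that is square-integrable at +∞ has no zeros and is not square-integrable at −∞. We normalize it by
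$$Q_s(r)=e^{(1-s)r}\big(1+O(e^{(2s-1)r})\big)\quad(r\to-\infty),\qquad Q_s(r)\sim\alpha_se^{-sr}\quad(r\to+\infty).\tag{3.5}$$
Here $\alpha_s>0$, and both expansions may be differentiated.

## 4. Gluing with exact cancellation

### 4.1 Stable families

Fix distinct *levels* $\xi_k\in(0,\Lambda)$, each isolated from the others, and multiplicities $m_k\ge1$. Choose $p_k\in C_c^\infty(0,\Lambda)$ with disjoint supports, $0\le p_k\le1$, and $p_k=1$ on an open interval $I_k\ni\xi_k$. Put
$$f_k(x)=(x-\xi_k)p_k(x),\qquad G_k(x)=\frac{1-p_k(x)}{x-\xi_k}\in C_0[0,\infty).$$

A *family* $X_t$ consists of metrics on a fixed surface of finite type, continuous in $C^\infty_{\rm loc}$, with $t$ in a compact box.

Consider finitely many levels, and a box with coordinates $t^k_{ij}$, $1\le i\le j\le m_k$. A family of hyperbolic surfaces over this box is *stable* if there are real test functions $u^k_1,\dots,u^k_{m_k}$ for which (S1)–(S3) below hold. The test functions must be continuous in $t$ in $L^2$, have norm less than 2, and be supported in a fixed compact set.

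- **(S1)** For some $\Lambda'\in(\Lambda,1/4)$ independent of $t$, the spectrum of $X_t$ in $[0,\Lambda']$ consists of exactly $m_k$ eigenvalues in a fixed compact subinterval of $I_k$ for each $k$, together with 0 if $X_t$ is closed.
- **(S2)** Each matrix $(\langle p_k(\Delta)u^k_i,u^k_j\rangle)_{ij}$ is greater than $\frac12\mathrm{Id}$.
- **(S3)** $D^k_{ij}(t):=\langle f_k(\Delta)u^k_i,u^k_j\rangle$ has strictly opposite signs on the two faces belonging to $t^k_{ij}$.

**Lemma 4.1.** A stable family contains a surface on which, for every $k$, all $m_k$ eigenvalues in $I_k$ equal $\xi_k$.

*Proof.* The $D^k_{ij}$ are continuous by Lemma 2.1(b), so they have a common zero by (Q4). By (S1), $\Pi=p_k(\Delta)$ is a spectral projection of rank $m_k$. By (S2), the $\Pi u^k_i$ form a basis of its range. Finally, $D^k_{ij}=\langle(\Delta-\xi_k)\Pi u^k_i,\Pi u^k_j\rangle$. ∎

The *core* of a surface of finite type is the compact set left after removing its open funnels and standard cusps.

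**Proposition 4.2.**

**(I)** For finitely many levels and every large $g$, there is a stable family of closed surfaces of genus $g$.

**(II)** Let $H_t$ be a noncompact stable family for $\xi_0,\dots,\xi_{k-1}$, with $m_k$ marked cusps that repel pairwise at $\xi_k$ for all $t$. Suppose that $m_{k+1}=1$ or $\xi_{k+1}>\xi_k$. Then there is a stable family $X_{t,t'}$ for $\xi_0,\dots,\xi_k$, with $m_{k+1}$ cusps that repel pairwise at $\xi_{k+1}$.

In (II), given $R$ and ε>0, we can also arrange that the $R$-neighbourhood of the core of $H_t$ ε-embeds in $X_{t,t'}$, and that this embedding carries over the old test functions.

We prove both parts together in §§4.2–4.5.

### 4.2 Construction

We use two joins, always respecting orientations.

**Collar join with parameter ℓ.** Take two standard cusps with logarithmic heights ρ and ρ′. Put $d=\log(1/\ell)$. Replace the cusps by the cylinder $|r|\le d$, where $\rho=d+r$ and $\rho'=d-r$. Give it the metric $dr^2+h^2d\theta^2$ with
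$$h=\zeta(\rho')e^{-\rho}+\zeta(\rho)e^{-\rho'}.$$
Here ζ is a fixed smooth cutoff, equal to 0 near 0 and to 1 on $[1,\infty)$. For $\rho,\rho'\ge1$,
$$h=2\ell\cosh r=e^{-\rho}(1+\ell^2e^{2\rho}).$$
The curvature is $-1+O(\ell^2)$ everywhere.

**Funnel join.** Take a funnel with boundary length $l$ and a cusp of large width $L$. Identify their angles, and identify their radial coordinates by $L/y=le^r/2$. The funnel is cut at $y=1$ and takes the place of the cusp. The two warping functions are related by
$$l\cosh r=\frac Ly\Big(1+\frac{l^2y^2}{4L^2}\Big).$$
Interpolate between them on $1\le y\le e$. The curvature is $-1+O(L^{-2})$.

Now fix a large constant Θ, to be chosen in §4.5, and let $n\to\infty$. For each new level $\lambda=\xi_k=s(1-s)$ put
$$\tau=n^{1-2s}.$$
Since $1/2<s<1$, we have $\tau\to0$ and $1/n=o(\tau)$. The new parameters are $t_{ii}\in[-\Theta,\Theta]$ and $t_{ij}\in[1/\Theta,\Theta]$ for $i<j$.

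From one fixed family in Corollary 3.3, with enough cusps, take the wells
$$W_i=W(\mu_i),\qquad\mu_i=\lambda+t_{ii}\sqrt\tau,\qquad1\le i\le m_k.$$
Join each pair $W_i,W_j$ by a *direct* collar with $\ell=t_{ij}/n$. Then attach the wells to a hub $H$ as follows.

**Case I.** Take wells and direct collars as above for all levels. Let $q$ be the total number of funnels of the wells, and let $H=H_n$ be given by Lemma 3.2 with $w=2$. Join each funnel to its own marked cusp. In defining the core of $H$, cut the marked cusps at $y=1$.

The resulting surface has Euler characteristic $-(n+n_0)$, where $n_0$ is the sum of the degrees of the wells. If $n+n_0$ is even, an even number of cusps remain. Pair them by *spare* collars with $\ell=n^{-2}$. We obtain a closed surface of genus $1+(n+n_0)/2$, so every large genus occurs.

**Case II.** Let $H=H_t$. Join a cusp of $W_i$ to the $i$-th marked cusp $c_i$ by a *hub* collar with $\ell=n^{-1/2}$. By Corollary 3.3, we may leave free $m_{k+1}$ cusps of $W_1$ that repel pairwise at $\xi_{k+1}$.

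In both cases call the glued surface $X$, and call its uniformization $\hat X$. The curvature of $X$ is $-1+O(1/n)$. By (Q3),
$$X\text{ and }\hat X\text{ are }(1+O(1/n))\text{-bilipschitz}.\tag{4.1}$$

For fixed $n$, cusp and funnel coordinates can be chosen continuously over the parameter box, so the surfaces $X$ form a family. So do the $\hat X$. Indeed, the conformal factors are uniformly bounded above and below, so continuity follows from elliptic estimates and the uniqueness of the complete conformal hyperbolic metric.

All error terms below are uniform in the parameters, for fixed Θ.

### 4.3 Counting eigenvalues

Let $Z$ be the disjoint union of the hub and the wells, and let $A$ be the union of their cores. In both $Z$ and $\hat X$, the complement of $A$ is a union of annuli. By (H), it has $\mu_1\ge1/4$.

By the formulas for the joins, the $\frac1{10}\log n$-neighbourhood of $A$ in either space $o(1)$-embeds in the other. We may therefore apply Theorem 1 in both directions, with $\eta=o(1)$.

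One direction gives at least $m_k$ eigenvalues of $\hat X$ in a fixed compact subinterval of each $I_k$. The other bounds the total number in $[0,\Lambda']$, for some Λ′>Λ, by $\sum m_k$ in Case II and by $1+\sum m_k$ in Case I. This proves (S1).

### 4.4 Test functions

Fix a new level and drop the index $k$. Write $\mu_i=s_i(1-s_i)$. Since $s_i-s=O(\sqrt\tau)$, we have $n^{s_i-s}\to1$. We may therefore replace $s_i$ by $s$ in all leading terms. Below, $b$, $a_c$ and $l_c$ denote the data of §3.3 for $W(\lambda)$.

Let $\phi_i$ be the ground state of $W_i$. Define $u_i$ on $X$ as follows.

- On the core and the unglued ends of $W_i$, put $u_i=\phi_i$.
- In a funnel join, put $u_i=\chi(y)\phi_i$.
- In a collar, let ρ be the coordinate coming from $W_i$. Replace the zero mode $b_ie^{(1-s_i)\rho}$ of $\phi_i$ by $b_i\ell^{s_i-1}Q_{s_i}(r)$, interpolating on $1\le\rho\le2$. Cut off $\phi_i^\perp$ on $d/2\le\rho\le d/2+1$. Finally, multiply by $\chi(e^{\rho'})$ in a hub collar, and by $\chi(e^{-r})$ in any other collar.

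Extend $u_i$ by zero. The $u_i$ have disjoint supports. By (3.3)–(3.5), their mass per unit length decays exponentially with the distance from the core of $W_i$. Hence $\|u_i\|\to1$, and $u_i$ has mass $o(1)$ beyond distance $\frac1{10}\log n$ from that core.

Put $z_i=(\Delta_X-\lambda)u_i$. We claim that, in $L^2$,
$$z_i=t_{ii}\sqrt\tau\,u_i+z_i^W+\sum_{j\ne i}z_{ij}+z_i^H+o(\sqrt\tau),\tag{4.2}$$
where $z_i^W$, $z_{ij}$ and $z_i^H$ have norm $O(\sqrt\tau)$. The first term is $(\mu_i-\lambda)u_i$. We obtain the others by listing the places where $(\Delta_X-\mu_i)u_i\ne0$.

**The well end of a collar.** By (3.5), the interpolation contributes $O(\ell^{2s_i-1})$, supported in $\rho\le2$. The change of metric and the cutoff of $\phi_i^\perp$ contribute $O(\ell^2)$, by the rapid decay of $\phi_i^\perp$.

All these terms are $o(\sqrt\tau)$, except the interpolation term in the hub collar. Call that term $z_i^W$, and put $z_i^W=0$ in Case I. For large $n$ we have $\|z_i^W\|\le C_1\sqrt\tau$, with $C_1$ independent of Θ.

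**The middle of a direct or spare collar.** The cutoff contributes $b\,\ell^{s-1}(\omega+o(1))$, supported in $-2\le r\le-1$, where
$$\omega=(\mathcal L-\lambda)\big(\chi(e^{-r})Q_s\big).$$
The area form is $2\ell\cosh r\,dr\,d\theta$, so the squared norm is $O(\ell^{2s-1})$. For spare collars this is $o(\tau)$. In the direct collar to $W_j$ it gives $z_{ij}=b_{ij}\ell^{s-1}\omega$, where $b_{ij}>0$ is the coefficient in (3.3) of the cusp used.

**The hub.** In Case I, the cutoff contributes $(\Delta\chi)\phi_i-2\partial_r\chi\,\partial_r\phi_i$. By (3.4), its leading term is
$$z_i^H=\sum_c\Big(\frac{l_c}{2L_c}\Big)^s(a_c\psi)_c,$$
where $c$ runs over the cusps joined to $W_i$. Its squared norm is $O(n^{-2s}\cdot n)=O(\tau)$.

In Case II, (3.5) gives the leading term
$$z_i^H=b\,\alpha_s\ell^{2s-1}\psi_{c_i}=b\,\alpha_s\sqrt\tau\,\psi_{c_i}.$$

This proves (4.2).

### 4.5 The interaction matrix

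We have $1-p=(x-\lambda)G$ and $f=(x-\lambda)-(x-\lambda)^2G$. Therefore, on $X$,
$$u_i-p(\Delta)u_i=G(\Delta)z_i=o(1),\qquad D_{ij}=\langle z_i,u_j\rangle-\langle G(\Delta)z_i,z_j\rangle.\tag{4.3}$$
By (4.1) and Lemma 2.1(a), passing to $\hat X$ changes the matrix entries in (S2) and (S3) by $O(1/n)=o(\tau)$. So the first identity proves (S2), and we may compute $D_{ij}$ on $X$.

**Diagonal entries.** The function $u_i$ has mass $o(1)$ on the supports of $z_{ij}$ and $z_i^H$. By (4.2) and (4.3),
$$|\tau^{-1/2}D_{ii}-t_{ii}|\le C_1+o(1).\tag{4.4}$$

**Off-diagonal entries.** For $i\ne j$ we have $\langle z_i,u_j\rangle=0$. The cores of the wells, the core of the hub and the middles of the direct collars are at mutual distance at least $\frac13\log n$. By Lemma 2.1(c),
$$D_{ij}=-\langle G(\Delta)z_{ij},z_{ji}\rangle-\langle G(\Delta)z_i^H,z_j^H\rangle+o(\tau).$$
By Lemma 2.1(b), up to $o(\tau)$ we may evaluate the first pairing on the complete hyperbolic cylinder and the second on $H$. On both of these spaces $G(\Delta)=(\Delta-\lambda)^{-1}$.

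*The direct term.* Write $\check v(r)=v(-r)$. We have $(\mathcal L-\lambda)^{-1}\omega=(\chi(e^{-r})-1)Q_s$, which equals $-Q_s$ on the support of $\check\omega$. Green's formula and (3.5) give
$$\langle(\mathcal L-\lambda)^{-1}\omega,\check\omega\rangle=\lim_{r\to\infty}\cosh r\,\big(Q_s\check Q_s'-\check Q_sQ_s'\big)=\tfrac12(2s-1)\alpha_s.$$
So the first pairing is $\tau\gamma_{ij}t_{ij}^{2s-1}+o(\tau)$, where $\gamma_{ij}=(2s-1)\alpha_sb_{ij}b_{ji}>0$.

*The hub term.* Put
$$\beta_{ij}=-\tau^{-1}\langle(\Delta_H-\lambda)^{-1}z_i^H,z_j^H\rangle.$$
For large $n$ we have $1/C_2\le\beta_{ij}\le C_2$, with $C_2$ independent of Θ. In Case I this follows from Lemma 3.2(b), because $\beta(\lambda)<0$, $\int a_c>0$ and $L_c\asymp n$. In Case II it follows from the repelling hypothesis and the compactness of the old parameter box.

Altogether,
$$\tau^{-1}D_{ij}=\beta_{ij}-\gamma_{ij}t_{ij}^{2s-1}+o(1).\tag{4.5}$$
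Choose $\Theta>C_1$ so large that, for all new levels and all $i<j$,
$$\gamma_{ij}\Theta^{1-2s}<1/C_2,\qquad\gamma_{ij}\Theta^{2s-1}>C_2.$$
For large $n$, (4.4) and (4.5) then give (S3). This proves part (I).

**The remaining points in Case II.** For large $n$, any prescribed neighbourhood of the core of $H_t$ embeds in $\hat X$ with distortion tending to 1. By Lemma 2.1(b) and compactness, the strict inequalities (S2) and (S3) for the old levels persist.

The reserved cusps of $W_1$ remain cusps in $\hat X$, by (4.1). The standard height $y$ of a point is determined by the length $2\operatorname{arsinh}(1/2y)$ of the shortest loop through it around the cusp. So by (4.1), the functions $\psi_c$ for $\hat X$ and for $W_1$ differ by $o(1)$ in $L^2$. On both surfaces the resolvent at $\xi_{k+1}$ equals $G_{k+1}(\Delta)$. By Lemma 2.1(b), these cusps still repel.

Finally, fix $n$ and truncate the new $u_i$ far out in the unglued ends. Their tails are uniformly small, so all strict inequalities persist. This proves Proposition 4.2. ∎

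## 5. Proofs of Theorems 2 and 3

**Proof of Theorem 2.** Take the distinct $\lambda_j$ as levels, with their multiplicities. Apply Proposition 4.2(I) and Lemma 4.1. ∎

**Proof of Theorem 3.** Fix $\Lambda\in(\nu,1/4)$. Let $\xi_0,\xi_1,\dots$ be the distinct values of the list in increasing order, with multiplicities $m_k$. If the list is finite, append a sequence of simple levels in $(\nu,\Lambda)$ decreasing strictly to ν.

In either case the levels are isolated and accumulate exactly at ν. Moreover $m_0=1$, and for every $k$ we have $m_{k+1}=1$ or $\xi_{k+1}>\xi_k$.

*Finite stages.* Start with the wells $W(\mu)$ for $|\mu-\xi_0|\le\delta$, with δ small, having $m_1$ cusps that repel pairwise at $\xi_1$. As test function take a truncation $u$ of the ground state φ. Then $D^0_{11}=(\mu-\xi_0)\langle u,\phi\rangle^2$, so this family is stable. Fix a base point in it.

Apply Proposition 4.2(II) repeatedly, carrying the base point along. At step $k$, require a $2^{-k}$-embedding of a ball about the base point. Choose this ball large enough to contain, for all parameter values, the image of the previous ball and the supports of all existing test functions.

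Lemma 4.1 gives pointed surfaces $(Y_k,o_k)$ whose spectrum in [0,Λ] is exactly $\xi_0,\dots,\xi_k$, with multiplicities $m_0,\dots,m_k$. Since $\prod(1+2^{-k})<\infty$, they have two further properties.

1. The injectivity radius at $o_k$ is bounded below.
2. For each $j$, the test functions of level $j$ are supported within a distance of $o_k$ that is bounded independently of $k$.

By the first property, a subsequence converges in the pointed smooth topology to a complete hyperbolic surface $Y$.

*The spectrum of the limit.* If $f\in C_c[0,\Lambda)$ vanishes at all levels, then $f(\Delta_{Y_k})=0$ for all $k$. By Lemma 2.1(b), $f(\Delta_Y)=0$. Hence
$$\sigma(Y)\cap[0,\Lambda)\subset\{\xi_0,\xi_1,\dots\}\cup\{\nu\}.$$
In particular, $p_j(\Delta_Y)$ is the projection onto $\ker(\Delta_Y-\xi_j)$.

Its rank is at most $m_j$. Otherwise there would be $m_j+1$ compactly supported functions $v_a$ for which the matrix $(\langle p_j(\Delta_Y)v_a,v_b\rangle)$ is positive definite. By Lemma 2.1(b) this would persist on $Y_k$ for large $k$, where the rank is $m_j$.

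Its rank is at least $m_j$. By the second property, for large $k$ we can transplant the level $j$ test functions from $Y_k$ to $Y$. By (S2) and Lemma 2.1(b), their matrix for $p_j(\Delta_Y)$ is positive definite.

Thus each $\xi_j$ is an isolated eigenvalue of multiplicity exactly $m_j$, and $\sigma_{\rm ess}(Y)\cap[0,\Lambda)=\{\nu\}$. This proves the statement for surfaces.

In higher dimensions, take the product of $Y$ with a flat torus whose first positive eigenvalue exceeds 1/4. Its curvature lies in [−1,0], and its spectrum below 1/4 is that of $Y$, with the same multiplicities. ∎
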